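\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\h}{\hbar}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Wigner--Dyson statistics on Heisenberg time scales]{Wigner--Dyson statistics on Heisenberg time scales and resolvent flows for weak random potentials}
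\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Random matrix theory predicts how the eigenvalues of a chaotic or weakly disordered quantum system fluctuate on the scale of their mean spacing. This scale corresponds to the \emph{Heisenberg time}, far beyond the Ehrenfest time. We prove the prediction for $-\h^2\Delta_g+\sigma\h^{1/2}V$ on a closed manifold of any dimension $d\geq 2$, where $V$ is a Gaussian potential with correlation length $\h$. At a fixed energy the rescaled eigenvalues converge to the $\Sine$ process of the Gaussian orthogonal ensemble, and the eigenfunctions are $O(\h^{-\tau})$ in $L^\infty$ for every $\tau>0$. In nonpositive curvature $\sigma$ may be any positive constant, and on an arbitrary manifold it may be any sufficiently small negative power of $\h$. The parametrix serves only as initial data for a stochastic flow of resolvents. The main point is a closed system of estimates for this flow when the disorder is a multiplication operator.
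\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Let $(M,g)$ be a closed Riemannian manifold of dimension $d\geq2$, and let $\hat H$ be the sum of $-\h^2\Delta_g$ and a real potential. To resolve the spectrum of $\hat H$ in windows of length $\h/\mathcal T$, one has to understand the propagator $e^{-it\hat H/\h}$ for $|t|\lesssim\mathcal T$. The Van Vleck formula writes its kernel as a sum over classical paths. Blair \cite{Blair} justified the formula on Ehrenfest time scales, typically $|t|\leq c|\log\h|$, with such spectral questions in view. B\'erard's logarithmic improvement of the Weyl law \cite{Berard} is the classical application of a parametrix of this length.

Neighboring eigenvalues are only about $\h^d$ apart, so they are resolved at the Heisenberg time $\mathcal T\approx\h^{1-d}$. The central prediction of the subject concerns this scale: after rescaling, the eigenvalues should be distributed like those of the Gaussian orthogonal ensemble (GOE). For chaotic classical dynamics this is the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}. For a weak random potential it goes back to Gor'kov and Eliashberg \cite{GE}, and Efetov \cite{Efetov} gave a nonrigorous derivation by supersymmetry. The closest rigorous results known to us fall into three groups.
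\begin{itemize}
\item \textbf{Long time parametrices.} Faure \cite{Faure} proved the trace formula for quantized Anosov maps up to any multiple of $|\log\h|$. Schubert \cite{Schubert} propagated certain Lagrangian states on hyperbolic surfaces up to time $\h^{-1/2}$. The outcome is a sum over exponentially many paths, and extracting local statistics from such sums remains heuristic.
\item \textbf{Random perturbations in semiclassical analysis.} Ingremeau and Vogel \cite{IV} improved the sup-norm bound for eigenfunctions by a power of $\h$, for random pseudodifferential perturbations of the Laplacian in negative curvature. Moy \cite{MoyTrace}, \cite{MoyStat} proved a trace formula for random perturbations near Anosov energy levels, and used it to study smoothed spectral statistics. His times are at most $c|\log\h|$, so each window still contains at least of order $\h^{1-d}/|\log\h|$ eigenvalues.
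\item \textbf{Random matrices and the Anderson model.} Universality is known for mean field matrices \cite{EY} and for band matrices \cite{YY}, where the independent entries far outnumber the dimension. For random potentials, quantum diffusion is known somewhat beyond the mean free time \cite{ESY}, \cite{BDH}. Valk\'o and Vir\'ag \cite{VV} obtained GOE statistics for the Anderson model along certain sequences of long thin boxes, using transfer matrices.
\end{itemize}

Here we prove GOE statistics for a weak random potential on a fixed manifold. To our knowledge this was not previously known for any manifold of dimension $d\geq2$.

\subsection{Spectral statistics on Heisenberg time scales}\label{SS:results}
We make the following assumptions.
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} \textbf{Assumptions on the manifold.} $(M,g)$ is smooth, closed and connected, and $d\geq2$. We work on the dilated manifold $X=(M,\h^{-2}g)$, whose volume is $N=\h^{-d}\mathrm{Vol}_g(M)$ and whose positive Laplacian is $H_0=-\h^2\Delta_g$. Let $\phi_j$ be a real orthonormal basis of $L^2(X)$ with $H_0\phi_j=\mu_j\phi_j$.
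\item\label{A2} \textbf{Assumptions on the potential.} Fix $\varphi\in C_c^\infty(\RR;[0,1])$ equal to $1$ on $[0,50]$, and put $v_j=\varphi(\mu_j)\phi_j$. With $\xi_j$ independent standard Gaussians, set
\begin{equation}\label{Hdef}
\hat H=-\h^2\Delta_g+\sigma\h^{1/2}V,\qquad V=\sum_j\xi_jv_j .
\end{equation}
The variance of $V(x)$ is comparable to $1$, and the correlation length of $V$ in $M$ is $\h$.
\item\label{A3} \textbf{Assumptions on the coupling.} One of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $M$ is arbitrary and $\sigma=\h^{-\veps}$.
\item $M$ has nonpositive sectional curvature and $\sigma>0$ is any constant.
\item For some $\alpha>0$, the pointwise Weyl law for $\sqrt{-\Delta_g}$ holds uniformly on $M$ with remainder $O(\lambda^{d-1-\alpha})$, as it does on flat tori, and $\sigma=\h^{\veps}$.
\end{enumerate}
In (i) and (iii), $0<\veps\leq\veps_0$, where $\veps_0>0$ depends only on $(M,g)$ and $\alpha$.
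\end{enumerate}
Let $\varrho(E)=\frac12(2\pi)^{-d}|\mathbb S^{d-1}|E^{\frac d2-1}$ be the Euclidean density of states. We write $\Sine$ for the bulk limit of the GOE eigenvalue process, normalized to have unit intensity.

\begin{theorem}\label{T:main}
Assume \ref{A1}--\ref{A3}, and let $E_j$ be the eigenvalues of $\hat H$. As $\h\to0$, the point process $\{\varrho(1)N(E_j-1)\}_j$ converges in distribution to $\Sine$.
\end{theorem}

\begin{theorem}\label{T:deloc}
Assume \ref{A1}--\ref{A3}, and let $\tau>0$. With probability $1-O(\h^\infty)$, every eigenfunction $u$ of $\hat H$ with eigenvalue in $[\frac12,\frac32]$ satisfies
\[
\|u\|_{L^\infty(M)}\leq\h^{-\tau}\|u\|_{L^2(M)},
\]
and every interval $I\subset[\frac34,\frac54]$ with $|I|\geq N^{\tau-1}$ contains $(1+o(1))N\int_I\varrho$ eigenvalues.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}[label=\textbf{\arabic*}.]
\item Theorem \ref{T:main} holds at a fixed energy and involves no averaging over $E$ or $\h$. Its proof uses one deep result on random matrices, the theorem of Landon, Sosoe and Yau \cite{LSY} recalled in \S\ref{S:GOE}.
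\item The mean free time of \eqref{Hdef} is comparable to $\sigma^{-2}$. In case (ii) it is arbitrarily long, and a diagonal argument gives Theorem \ref{T:main} for some $\sigma=\sigma(\h)$ tending to $0$. The Ehrenfest time parametrix is what makes this possible. In case (iii) the mean free time is a negative power of $\h$.
\item We do not prove the conjecture of \cite{BGS} for the Laplacian itself. Our potential is random and depends on $\h$, and it is the source of the universality: the theorem holds on flat tori as well.
\item The hypothesis that $\varphi=1$ on $[0,50]$ makes scattering on the energy shell isotropic. We have not tried to optimize it, or any of the exponents below.
\end{enumerate}

\subsection{Resolvent flows for multiplicative disorder}\label{SS:method}
We switch the potential on as a Brownian motion and move the spectral parameter along a characteristic, as in \cite{SW}, \cite{DY}, \cite{YY}. The difficulty is that a potential contains only about $N$ independent variables, while the corresponding GOE matrix contains about $N^2$. Black, Drogin and Hern\'andez \cite{BDH} compensate for this with $L^p\to L^q$ resolvent bounds, and we borrow that idea.

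Two observations take us to the scale of the level spacing. The first (\S\ref{S:local}) is that three quantities control one another along the flow with no accumulating loss: the diagonal of the resolvent kernel, the $L^4$ norm of its rows, and the operator norms of its pointwise squares. The second (\S\ref{S:fourth}) is that a quadratic form measuring the failure of Wick's rule for $\int u_iu_ju_ku_l$ is almost conserved. Consequently, on a short spectral window the last increment of the potential is a GOE matrix plus a scalar, up to a small error in total variation. Universality then follows as in the dynamical approach to random matrices \cite{EY}.

\subsection{Notation}\label{SS:notation}
We write $A\lesssim B$ if $A\leq CB$, and $A\la B$ if $A\leq C(\log N)^CB$, with $C$ independent of $\h$. The parameter $\h$ is always small. An event holds \emph{with overwhelming probability} if its probability is $1-O(\h^\infty)$. All integrals and norms are taken on $X$. The norm on $L^2$ operators is $\|\cdot\|$, and $J$ is the orthogonal projection onto constants, with $J^\perp=1-J$.

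We identify an operator $Y$ with its kernel. Thus $Y_x=Y(\cdot,x)$, $Y^T$ is the transpose, and $Y\circ Y'$ is the pointwise product of kernels. We set
\[
\|Y\|_{(p)}=\sup_x\max\big(\|Y(\cdot,x)\|_p,\|Y(x,\cdot)\|_p\big).
\]
Young's inequality reads $\|Y\|_{p\to q}\leq\|Y\|_{(r)}$ for $1+\frac1q=\frac1p+\frac1r$. The case $p=q$ is Schur's test. Finally, $t_1=\sigma^2\h$ and $\nu=\h^{1/3}$.

\section{The parametrix and the initial data}\label{S:initial}
\subsection{Reduction to the energy shell}
Fix $\chi\in C_c^\infty((-9,9);[0,1])$ equal to $1$ on $[-4,4]$, and let $\Pi=\chi(H_0)$. We call a function \emph{band limited} if it lies in the range of $\mathbf 1_{[0,9]}(H_0)$. This space has dimension $O(N)$. Put
\[
\Cc=\varphi(H_0)^2,\qquad \Sc[Y]=\sum_jv_jYv_j=\Cc\circ Y .
\]
We use the following standard consequences of the semiclassical calculus \cite{Zworski}, uniformly for $E\in[\frac14,2]$ and $|z-E|\leq1$.
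\begin{enumerate}[label=(C\arabic*)]
\item The operator $R=(1-\Pi)(H_0-z)^{-1}$ is uniformly bounded on every $L^p$, $1\leq p\leq\infty$. The kernels of $\Pi$, $\Cc$ and $R\Pi$ are $O(\langle d_X(x,y)\rangle^{-\infty})$. In particular the positivity preserving map $\Sc$ satisfies $\|\Sc[Y]\|\lesssim\min(\|Y\|,\|Y\|_{(\infty)})$.
\item If $f,f'$ are band limited, then $\|(1-\Cc)(ff')\|_2=O(\h^\infty)\|f\|_2\|f'\|_2$. Indeed, $ff'$ is microlocalized in $|\xi|\leq6$.
\item $\Sc[(1-\Pi^2)(H_0-E)^{-1}]=s_E(H_0)+O(\h)$, where $s_E$ is real, bounded and Lipschitz. Indeed, the principal symbol of the left side is a convolution of two smooth radial functions.
\end{enumerate}
Define
\[
k_E=(2\pi)^{-d}\int_{\RR^d}\frac{\chi(|\xi|^2)^2}{|\xi|^2-E-i0}\,d\xi,\qquad \Sigma_E=k_E+s_E(E).
\]
Then $k_E$ is smooth in $E$ and $\Im\Sigma_E=\Im k_E=\pi\varrho(E)$.

Let $H$ be the sum of $H_0$ and a real potential. For $\eta=\Im z>0$ we use the notation
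\begin{gather*}
G=(H-z)^{-1},\qquad U=G\Pi,\qquad K=\Pi G\Pi,\qquad a(x)=K(x,x)-k_E,\\
F=K\circ\bar K,\qquad F^\perp=J^\perp FJ^\perp,\qquad T=K\circ K .
\end{gather*}
The kernels $G,K,F,T$ are symmetric. The spectral theorem gives
\begin{equation}\label{absG}
|G(E+i\eta)|\lesssim1+\int_{|E'-E|\leq1/8}\frac{\Im G(E'+i\eta)}{|E'-E|+\eta}\,dE' \qquad (0<\eta\leq\tfrac18).
\end{equation}

\begin{lemma}\label{L:shell}
Suppose $\|H-H_0\|\leq\nu$, $E\in[\frac14,2]$, $|z-E|\leq\nu$ and $\eta\leq\nu^2$. Suppose also that $\|a\|_\infty\lesssim1$ and $\|K\|_{(\infty)}\la1$. Then
\begin{gather}
\|U-K\|_{(p)}\lesssim1+\nu\|K\|_{(p)},\qquad \|U\|_{(2)}+\|K\|_{(2)}+\nu^{-1}\|U-K\|_{(2)}\lesssim\eta^{-1/2},\label{UK}\\
\int F(x,y)\,dy=\eta^{-1}\big(\pi\varrho(E)+O(\|a\|_\infty+\nu)\big).\label{rowsum}
\end{gather}
Moreover $\|\Sc[G]\|\la1$, and
\begin{equation}\label{selfenergy}
\Sc[G]-\Sigma_E=a+\mathcal R+Y(H-z)+(H-z)Y',\qquad \|\mathcal R\|\la\nu,\quad\|Y\|+\|Y'\|\la1 .
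\end{equation}
Every eigenfunction $u$ of $H$ with eigenvalue in $[\frac14,2]$ satisfies $\|u-\Pi u\|_p\lesssim\nu\|\Pi u\|_p$.
\end{lemma}
\begin{proof}
Let $B=(1+R(H-H_0))^{-1}$, so that $B=1+O(\nu)$ on every $L^p$. Applying $R$ to $(H-z)G=1$ gives $G=B(\Pi G+R)$. In the same way $u=B\Pi u$, with $z$ equal to the eigenvalue, which is the last claim. The formula for $G$ and its transpose yield
\begin{equation}\label{Gformula}
U=B(K+R\Pi),\qquad G=BKB^T+(1-\Pi^2)(H_0-E)^{-1}+O_{L^2\to L^2}(\nu).
\end{equation}
This gives the first bound in \eqref{UK}; for the rows we use the $L^\infty$ bound on $B-1$ and Minkowski's inequality. The rest of \eqref{UK}, and \eqref{rowsum}, follow from the Ward identity $\|U_x\|_2^2=\eta^{-1}\Im K(x,x)$ and from $1\leq\nu\eta^{-1/2}$.

Since $\|BKB^T-K\|_{(\infty)}\la\nu$, (C1) and (C3) show that $\Sc[G]-\Sc[K]-s_E(H_0)$ has norm $\la\nu$, and that $\|\Sc[K]\|\la1$. By (C2), $\Pi\Sc[K]\Pi=\Pi(k_E+a)\Pi+O(\h^\infty)$. Both $1-\Pi$ and $s_E(H_0)-s_E(E)$ are products of $H_0-E$ with bounded functions of $H_0$. As $H_0-E=H-z+O(\nu)$, we obtain \eqref{selfenergy}.
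\end{proof}

\subsection{The parametrix up to the mean free time}
Let $K^0(z)$ denote $K$ when $H=H_0$. Fix a small $c_0>0$ depending only on $d$. In case (ii) of \ref{A3} we may choose $\veps>0$ freely, so that in all cases
\begin{equation}\label{t1range}
\h^{1+2\veps}\leq t_1\leq\h^{1-2\veps}.
\end{equation}

\begin{lemma}\label{L:param}
There is $b\in(0,\frac14]$, independent of small $\veps$, such that for $E\in[\frac14,2]$
\begin{equation}\label{Weyl}
|K^0(E+i\eta)(x,x)-k_E|\lesssim\h^b,\qquad c_0t_1\leq\eta\leq t_1/c_0 .
\end{equation}
If $\ell=\h^{-1+3\veps}$ and $\ell/2\leq d_X(x,y)\leq\ell$, then $|K^0(E+i/\ell)(x,y)|\gtrsim\ell^{(1-d)/2}$.
\end{lemma}
\begin{proof}
Write $K^0(z)=\int f_z(s)\cos(s\sqrt{H_0})\,ds$. Then $f_z(s)-\frac{i}{2\sqrt z}e^{i\sqrt z|s|}$ decays rapidly, uniformly in $z$. We truncate the integral smoothly to $|s|\leq S/\h$.

If $\eta\geq\h^{1-\veps}$, let $S$ be half the injectivity radius of $M$. The discarded kernel is $O(\h^\infty)$. By the Hadamard parametrix \cite[Chapters 2--3]{SoggeBook}, the remaining kernel agrees with the Euclidean one to leading order. It equals $k_E+O(\eta)$ on the diagonal. At $\eta=1/\ell$ and distance $r\in[\ell/2,\ell]$ it equals $c(z)r^{(1-d)/2}e^{i\sqrt zr}(1+o(1))$, with $|c(z)|$ comparable to $1$. This proves the last claim, and \eqref{Weyl} in case (i).

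In case (ii), take $S=c_1|\log\h|$. The discarded multiplier, as a function of $\mu=\sqrt{H_0}$, is $O(e^{-c\sigma^2S}\h^{-1}\langle(\mu-\sqrt E)/\h\rangle^{-\infty})$ plus a negligible term. By H\"ormander's bound $\mathbf 1_{[\mu,\mu+\h]}(\sqrt{H_0})(x,x)\lesssim\h\langle\mu\rangle^{d-1}$, its kernel is $O(e^{-c\sigma^2S})$. For the remaining part we use the Hadamard parametrix on the universal cover \cite{Berard}, \cite[\S3.6]{SoggeBook}. The trivial loop contributes $k_E+O(\h+e^{-c\sigma^2S})$, and all other loops together contribute $O(\h^{(d-1)/2}e^{CS})$. Now take $c_1$ small.

In case (iii), an integration by parts against the spectral function gives the error $O(\eta+\h^{1+\alpha}/\eta)$, which suffices if $\veps\leq\alpha/4$.
\end{proof}

From now on $\veps$ is small in terms of $b$ and $(M,g)$, and we put $\gamma=\h^{10d\veps}$.

\begin{lemma}\label{L:initial}
Let $E\in[\frac12,\frac32]$, $t_f\in[t_1/2,t_1]$, $0<\eta_f\leq t_1$, and $z_0=E+i\eta_f+t_f\Sigma_E$. Put $\eta_0=\Im z_0$. For $H=H_0$ and $z=z_0$ we have
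\begin{equation}\label{init1}
\|a\|_\infty\lesssim\h^b,\qquad\|K\|_{(\infty)}\lesssim\log N,\qquad\eta_0\|K\|_{(4)}^4\leq\h^b,
\end{equation}
and $\|(1-t\Xi)^{-1}\|\leq3/\gamma$ for $\Xi\in\{F^\perp,T\}$ and $0\leq t\leq t_f$.
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{Weyl} and \eqref{absG}. For an interval $I\subset[\frac18,3]$ of length $\h$, Sogge's estimates \cite{Sogge} give, on $X$,
\[
\|\mathbf 1_I(H_0)\|_{2\to4}\lesssim\h^{3/8},\qquad\|\mathbf 1_I(H_0)\|_{2\to\infty}\lesssim\h^{1/2}.
\]
Summing over such intervals and using \eqref{t1range}, we get $\|K\|_{(4)}\la\h^{-1/8-2\veps}$. This gives the third bound.

For the last claim we need a spectral gap. Consider the Dirichlet form
\[
\mathcal E_z(f)=\tfrac12\iint|K^0(z)(x,y)|^2|f(x)-f(y)|^2=\tfrac12\big\|[K^0(z),f]\big\|_{\HS}^2,\qquad Jf=0 .
\]
Cover $X$ with bounded overlap by $n_0\approx\h^{-3d\veps}$ balls of radius $\ell/100$. Since $X$ is connected, any two of them are joined by a chain of $O(n_0)$ balls in which points of consecutive balls are at distance between $\ell/2$ and $\ell$, and no link occurs more than twice. Cauchy--Schwarz along these chains gives
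\[
2N\|f\|_2^2=\iint|f(x)-f(y)|^2\lesssim n_0^3\iint_{\ell/2\leq d_X(x,y)\leq\ell}|f(x)-f(y)|^2 .
\]
As $N\approx n_0\ell^d$, Lemma \ref{L:param} yields $\mathcal E_{z'}(f)\gtrsim\ell n_0^{-2}\|f\|_2^2$ at $z'=\Re z_0+i/\ell$.

The quantity $|(\mu-z)^{-1}-(\mu'-z)^{-1}|$ increases as $\Im z$ decreases, and $(1-\chi(\mu)^2)(\mu-z)^{-1}=O(1)$. Expand the Hilbert--Schmidt norm in the basis $\phi_j$; only pairs with $\min(\mu_i,\mu_j)\leq9$ contribute. We find $\mathcal E_{z'}(f)\leq2\mathcal E_{z_0}(f)+C\|f\|_2^2$. Hence $t_f\mathcal E_{z_0}(f)\geq\gamma\|f\|_2^2$. Together with \eqref{rowsum} and $\pi\varrho(E)t_f\leq\eta_0$, this gives
\[
t_fF^\perp\leq1-\gamma+O(\h^b)\leq1-\gamma/2 .
\]

The operator $F-\Re T=2\Im K\circ\Im K$ is nonnegative, by the Schur product theorem. Also $(T1)(x)=\partial_zK(x,x)+O(1)=O(\h^b/\eta_0)$, by \eqref{Weyl} and Cauchy's estimate. Thus $T=J^\perp TJ^\perp+O(\h^b/\eta_0)$, and so $t_f\Re T\leq1-\gamma/3$. Since $T$ is symmetric, $\Re T$ is its Hermitian part. In both cases the Hermitian part of $1-t\Xi$ is therefore at least $\gamma/3$.
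\end{proof}

\section{The local law down to the level spacing}\label{S:local}
Let $W_j$ be independent Brownian motions, and put
\[
V_t=\sum_jW_j(t)v_j,\qquad H_t=H_0+V_t .
\]
Then $H_{t_1}$ has the law of $\hat H$. With overwhelming probability $\sup_{t\leq t_1}\|V_t\|_\infty\leq\nu$. Define
\[
\delta=\delta(\eta)=\max\big((N\eta)^{-1},\h^b\big).
\]

\begin{proposition}\label{P:local}
Let $\tau>0$. With overwhelming probability, for all $t\in[t_1/2,t_1]$, $E\in[\frac12,\frac32]$ and $N^{\tau-1}\leq\eta\leq t_1$, the kernels associated with $H_t$ and $z=E+i\eta$ satisfy
\[
\|K\|_{(\infty)}\la1,\qquad\|a\|_\infty\lesssim\delta^{0.49},\qquad\|F^\perp\|+\|T\|\lesssim\frac{\delta^{1/5}}{\eta}+\frac1{\gamma t_1}.
\]
\end{proposition}

We use the matrix martingale inequality in the following form (see \cite{Tropp}, \cite{BGM}). Let $\mathcal M_t=\sum_j\int_0^tY_j\,dW_j$ take values in $n\times n$ matrices, and suppose that $\int_0^t(\|\sum Y_j^*Y_j\|+\|\sum Y_jY_j^*\|)\,ds\leq v$ surely. Then
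\begin{equation}\label{azuma}
\mathbb P\Big(\sup_{s\leq t}\|\mathcal M_s\|>u\sqrt v\Big)\leq2ne^{-u^2/2}.
\end{equation}
We apply it with $u=\log N$, once for each dyadic value of $\eta$. All our operator valued martingales act on a fixed space of dimension $O(N^2)$, spanned by products of two band limited functions. All quantities are H\"older continuous in the points of $X$ and in the parameters, with polynomially bounded constants. A net argument therefore makes the estimates uniform, and we do not repeat it.

\begin{proof}[Proof of Proposition \ref{P:local}]
Fix a target $(t_f,E,\eta_f)$ in the stated range, and let $z_0$ be as in Lemma \ref{L:initial}. We evaluate all kernels for $H_t$ at $z_t=z_0-t\Sigma_E$, $0\leq t\leq t_f$. Then $\eta=\Im z_t$ decreases at the rate $\pi\varrho(E)$, and $\delta$ is nondecreasing and at most $N^{-c}$. It\^o's formula gives
\begin{equation}\label{flow}
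dG=-G\,dV\,G+G(\Sc[G]-\Sigma_E)G\,dt,\qquad dK=-U^T\,dV\,U+\Lambda\,dt,
\end{equation}
where $\Lambda=U^T(\Sc[G]-\Sigma_E)U$.

For $\Xi\in\{F^\perp,T\}$ let $\hat\Xi(t)=\Xi(0)(1-t\Xi(0))^{-1}$. Then $\hat\Xi'=\hat\Xi^2$, and $\|\hat\Xi\|\lesssim(\gamma\eta_0)^{-1}$ by Lemma \ref{L:initial} and Schur's test. We stop the process when $\|V_t\|_\infty$ reaches $\nu$, or when equality first holds in one of
\begin{equation}\label{boot}
\|K\|_{(\infty)}\leq\log^2N,\quad\|a\|_\infty\leq\delta^{0.49},\quad\|K\|_{(4)}^4\leq\frac{\kappa}{\eta},\quad\|\Xi-\hat\Xi\|\leq\frac{\delta^{1/5}}\eta,\qquad\text{where }\kappa=\delta^{0.99}.
\end{equation}
These inequalities are strict at $t=0$, by \eqref{init1}. It suffices to improve each of them up to the stopping time, with overwhelming probability.

\smallskip\noindent\emph{Step 1: consequences of \eqref{boot}.}
Lemma \ref{L:shell} applies. By \eqref{selfenergy}, $\Lambda=U^T(a+\mathcal R)U+U^TY\Pi+\Pi Y'U$. Using \eqref{UK}, $\|U\|\leq\eta^{-1}$ and interpolation, we get
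\begin{equation}\label{drift}
\|\Lambda\|_{(p)}\lesssim\delta^{0.49}\eta^{-1-1/p}\quad(2\leq p\leq\infty),\qquad|\Lambda(x,x)-(Ta)(x)|\la\nu/\eta .
\end{equation}
Also $\|U\|_{(4)}^4\lesssim\kappa/\eta$. Put $\Theta=\min(1,\eta/(\gamma\eta_0))+\delta^{1/5}$. Schur's test gives $\|\Xi\|\lesssim1/\eta$, so by \eqref{boot}, \eqref{rowsum} and \eqref{UK},
\begin{equation}\label{theta}
\|\Xi\|+\|\hat\Xi\|+\Big\|U\circ\bar U-\frac{\pi\varrho(E)}\eta J\Big\|\lesssim\frac\Theta\eta,\qquad\Big\|FJ-\frac{\pi\varrho(E)}\eta J\Big\|\lesssim\frac{\delta^{0.49}}\eta .
\end{equation}

We shall use Gronwall's inequality in the following form. Let $0<\beta\leq1$, $c_1\geq0.2$, $c_2\geq0$ and $A>0$. Then
\begin{equation}\label{gronwall}
\Phi(t)\leq A\delta^{c_1}\eta^{-c_2}+C_0\int_0^t\Theta^\beta\Phi\,\frac{ds}\eta\quad\Longrightarrow\quad\Phi\lesssim_\beta A\delta^{c_1-0.001}\eta^{-c_2}.
\end{equation}
Indeed, on the interval where $\eta\leq\gamma\eta_0$ we have $\int\Theta^\beta ds/\eta\lesssim_\beta1$. The earlier interval contributes a factor $\gamma^{-C_1}$, with $C_1$ independent of $\beta$. On that interval $\delta=\h^b$, because $N\gamma\eta_0\geq\h^{-b}$. In every application $C_0$ depends only on $(M,g)$, so we can choose $\veps$ with $\gamma^{-C_1}\leq\h^{-b/1000}$, and \eqref{gronwall} follows.

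\smallskip\noindent\emph{Step 2: the entries of $K$.}
Since $0\leq\Cc\leq1$, the martingale part of $K(x,y)$ has quadratic variation at rate at most $\|U_xU_y\|_2^2\lesssim\kappa/\eta$. It is therefore $\la\delta^{0.495}$. With \eqref{drift}, this gives $\|K(t)-K(0)\|_{(\infty)}=o(1)$, which improves the first bound in \eqref{boot}. On the diagonal we obtain
\begin{equation}\label{aeq}
\Big\|a(t)-\int_0^tTa\,ds\Big\|_\infty\leq\delta^{0.494}.
\end{equation}
Interpolating \eqref{theta} with $\|T\|_{\infty\to\infty}\lesssim1/\eta$ gives $\|T\|_{p\to p}\lesssim\Theta^{2/p}/\eta$. So \eqref{gronwall} yields $\|a\|_p\lesssim_pN^{1/p}\delta^{0.493}$. We also have $\|T\|_{p\to\infty}\la1/\eta$, by \eqref{UK} and the bound on $\|K\|_{(\infty)}$. Inserting this in \eqref{aeq} gives $\|a\|_\infty\la N^{1/p}\delta^{0.493}$. For $p$ large in terms of $\tau$ and $b$, this improves the second bound.

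\smallskip\noindent\emph{Step 3: the $L^4$ norm.}
Let $Q_x=\|K_x\|_4^4$ and $Q=\sup_xQ_x$. It\^o's formula gives
\[
dQ_x\leq C\Big(\big\langle|U_x|^2,(U\circ\bar U)|K_x|^2\big\rangle+Q^{3/4}\|\Lambda\|_{(4)}\Big)dt+d\mathcal M_x .
\]
By \eqref{theta}, \eqref{UK} and \eqref{drift}, the expression in parentheses is
\[
\lesssim\frac1{N\eta^3}+\frac\Theta\eta(1+Q)+\frac{\delta^{1.2}}{\eta^2}.
\]
The quadratic variation of $\mathcal M_x$ has rate
\[
\lesssim\big\|U_x\cdot U(|K_x|^2\bar K_x)\big\|_2^2\leq\|U\|_{(4)}^2\|U\|_{4/3\to4}^2\,Q^{3/2}.
\]
To estimate the middle factor, write $U=U'+U''$, where $U'$ retains the values of the kernel of modulus greater than $\kappa^{1/3}$. The bound on $\|U\|_{(4)}$ gives $\|U'\|_{(2)}\lesssim\kappa^{1/6}\eta^{-1/2}$ and $\|U'\|_{(1)}\lesssim\eta^{-1}$. Hence $\|U''\|\lesssim\eta^{-1}$, while $\|U''\|_{1\to\infty}\leq\kappa^{1/3}$. Young's inequality for $U'$ and interpolation for $U''$ give
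\[
\|U\|_{4/3\to4}\lesssim\kappa^{1/6}\eta^{-1/2}.
\]
Consequently $|\mathcal M_x|\la\kappa^{7/6}/\eta$. Altogether,
\[
Q(t)\leq\delta^{0.998}\eta^{-1}+C_0\int_0^t\Theta Q\,\frac{ds}\eta ,
\]
and \eqref{gronwall} improves the third bound.

\smallskip\noindent\emph{Step 4: the kernels $F$ and $T$.}
Let $K^\sharp$ be $K$ or $\bar K$, and define $U^\sharp$ likewise. The It\^o correction for $K\circ K^\sharp$ has kernel $\int U_xU_y\,\Cc(U^\sharp_xU^\sharp_y)$. If $U$ is replaced by $K$, then by (C2) this is the kernel of the operator $(K\circ K^\sharp)^2$, up to $O(\h^\infty)$. By \eqref{UK},
\[
\int\|U_xU_y\|_2^2\,dy\lesssim\eta^{-2},\qquad\int\|U_xU_y-K_xK_y\|_2^2\,dy\lesssim\nu^2\eta^{-2}.
\]
So by Schur's test the replacement costs $O(\nu\eta^{-2})$ in operator norm. Similarly $\|K^\sharp\circ\Lambda\|\leq\|K\|_{(2)}\|\Lambda\|_{(2)}\lesssim\delta^{0.49}\eta^{-2}$. Using the second part of \eqref{theta} to project $F^2$, we find in both cases
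\[
d\Xi=\big(\Xi^2+O(\delta^{0.49}\eta^{-2})\big)dt+d\mathcal M .
\]
The coefficients of $\mathcal M$ are built from the symmetric kernels $Y_j=K^\sharp\circ(U^Tv_jU)$ and their conjugates. For $f\in L^2$ we have $(Y_jf)(x)=\int v_j\,U_x\cdot U(fK^\sharp_x)$. Since $\|U\|_{2\to4}^2\leq\|U\|\,\|U\|_{(2)}\lesssim\eta^{-3/2}$,
\[
\sum_j\|Y_jf\|_2^2\leq\int\|U_x\|_4^2\,\|U(fK^\sharp_x)\|_4^2\,dx\leq\|U\|_{(4)}^2\|U\|_{2\to4}^2\|K\|_{(2)}^2\|f\|_2^2\lesssim\kappa^{1/2}\eta^{-3}\|f\|_2^2 .
\]
By \eqref{azuma}, $\|\mathcal M\|\la\kappa^{1/4}/\eta$. Subtracting the equation for $\hat\Xi$ and using \eqref{theta}, we get
\[
\|\Xi-\hat\Xi\|\leq\delta^{0.24}\eta^{-1}+C_0\int_0^t\Theta\|\Xi-\hat\Xi\|\frac{ds}\eta .
\]
Now \eqref{gronwall} improves the last bound. Thus \eqref{boot} holds up to time $t_f$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:deloc}]
Let $u_j$ be real orthonormal eigenfunctions of $H_t$ with eigenvalues $E_j$, where $t\in[t_1/2,t_1]$. Then $\Im K(x,x)=\sum_j(\Pi u_j(x))^2\Im(E_j-z)^{-1}$. Taking $z=E_j+iN^{\tau-1}$ and using the last part of Lemma \ref{L:shell}, we get
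\begin{equation}\label{supnorm}
\|u_j\|_\infty^2\lesssim N^{\tau-1},\qquad E_j\in[\tfrac12,\tfrac32].
\end{equation}
Next, $\|\Pi u_j\|_2=1+O(\nu)$ for $E_j\in[\frac14,2]$, and $\sum_j\|\Pi u_j\|_2^2\lesssim N$. Integrating in $x$ therefore gives, in the range of Proposition \ref{P:local},
\begin{equation}\label{dos}
\frac1N\sum_{E_j\in[1/4,2]}\Im\frac1{E_j-E-i\eta}=\pi\varrho(E)+o(1).
\end{equation}
The sup-norm bound follows from \eqref{supnorm}, since $\tau$ is arbitrary. The counting statement follows on integrating \eqref{dos} over $E\in I$ with $\eta=N^{\tau/2-1}$.
\end{proof}

\section{Fourth moments of eigenfunctions}\label{S:fourth}
We fix the parameters
\[
m=\h^{-b/10},\qquad n=m^{1/100},\qquad\Gamma=n^{1/20},\qquad t_2=t_1-\Gamma/N,
\]
and apply Proposition \ref{P:local} with $\tau$ so small that $N^\tau\leq\Gamma^{1/2}$. Let $\Omega$ be the event on which its conclusions and the bound $\sup_t\|V_t\|_\infty\leq\nu$ hold. From now on $u_i,E_i$ are the eigenfunctions and eigenvalues of $H_{t_2}$. Put
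\[
e_{ijkl}=N\langle u_iu_j,\Cc(u_ku_l)\rangle-\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk},\qquad\Ic=\{i:N|E_i-1|\leq n\}.
\]

\begin{proposition}\label{P:wick}
With probability $1-o(1)$, we have $\sum_{i,j,k,l\in\Ic}e_{ijkl}^2\leq n^{-2}$.
\end{proposition}

\subsection{An almost conserved quantity}
Let $\Ds\in L^2(X)^{\otimes4}$ be the deterministic real symmetric tensor given by
\[
\Ds(f_1,\dots,f_4)=\int\prod_{i=1}^4\Pi f_i-\frac1N\sum_{\{ij|kl\}}\Big(\int\Pi f_i\,\Pi f_j\Big)\Big(\int\Pi f_k\,\Pi f_l\Big),
\]
where the sum runs over the three pairings. Contracting two of its indices with an operator $A$ gives $\Pi\,\mathsf d[\Pi A\Pi]\,\Pi$, where
\begin{equation}\label{contract}
\mathsf d[A]=J^\perp(\operatorname{diag}A)-N^{-1}(A+A^T).
\end{equation}
Here $(\operatorname{diag}A)(x)=A(x,x)$, and the first term acts by multiplication. For nonnegative operators $A_i$, set
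\[
[A_1,A_2,A_3,A_4]=N^{-2}\langle\Ds,(A_1\otimes A_2\otimes A_3\otimes A_4)\Ds\rangle .
\]
This expression is monotone in each argument.

We follow the characteristic $z_t=1+im/N+(t_2-t)\Sigma_1$ for $t_3\leq t\leq t_2$, where $t_3$ is the time at which $\eta=\Im z_t$ equals $m^4/N$. On this interval $t\geq t_1/2$, $\delta=(N\eta)^{-1}$, $\nu\leq\delta^{3.04}$, and $(\gamma t_1)^{-1}\leq\delta^{1/5}/\eta$. For $y\in[0,\infty)^4$ put
\[
\rho_i=\Im(H_t-z_t-iy_i)^{-1},\qquad\Qc_t(y)=[\rho_1,\rho_2,\rho_3,\rho_4],\qquad q(t)=\sup_y\EE\,\Qc_t(y).
\]

\begin{lemma}\label{L:conserved}
We have $q(t_2)\la m^{-3.04}$.
\end{lemma}
\begin{proof}
Every quantity below is deterministically bounded by a power of $N$. We may therefore estimate on $\Omega$, at a cost of $O(\h^\infty)$ in expectation. Let $G=(H_t-z_t)^{-1}$ and $\omega=\Pi|G|\Pi$. For every $y_i\geq0$ we have $\rho_i\leq|(H_t-z_t-iy_i)^{-1}|\leq|G|$.

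\smallskip\noindent\emph{Step 1: bounds for the weight.}
Clearly $\|\omega\|\leq1/\eta$, and $\|\omega\|_{(\infty)}\la1$ by \eqref{absG}. We claim that
\begin{equation}\label{weight}
\|\omega^{1/2}f\omega^{1/2}\|_{\HS}^2\la\delta^{1/15}\eta^{-1}\|f\|_2^2\qquad\text{if }Jf=0 .
\end{equation}
Split $|G|$ according to whether $|H_t-\Re z_t|\leq\eta\delta^{-1/15}$ or not. This writes $\omega=\omega_1+\omega_2$, with $0\leq\omega_1\lesssim\delta^{-1/15}\Im K$ and $0\leq\omega_2\leq\delta^{1/15}/\eta$. By Proposition \ref{P:local},
\[
\Tr(\Im K\,f\,\Im K\,\bar f)=\tfrac12\langle f,(F-\Re T)f\rangle\lesssim\delta^{1/5}\eta^{-1}\|f\|_2^2 .
\]
Each term of $\Tr(\omega f\omega\bar f)$ that contains $\omega_2$ is at most $\|\omega_2\|\Tr(\omega|f|^2)$. This proves \eqref{weight}. With \eqref{contract} it gives
\begin{equation}\label{dbound}
\|\omega^{1/2}\mathsf d[A]\omega^{1/2}\|_{\HS}^2\la\delta^{1/15}\eta^{-1}\|J^\perp\operatorname{diag}A\|_2^2+\delta^2\|A\|_{\HS}^2 .
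\end{equation}
Estimating the two parts of $\Ds$ separately, we also have
\begin{equation}\label{crude}
[1,|G|,|G|,|G|]\lesssim N^{-2}\iint|\Pi^2(x,x')||\omega(x,x')|^3+N^{-4}\Tr\omega\,\Tr\omega^2\la N^{-1}.
\end{equation}
Hence $\Qc_t(y)\la(N(\eta+\max y_i))^{-1}$. In particular $\Qc_t(y)\la m^{-4}$ if $t=t_3$ or if $\max y_i\geq m^4/N$. Finally, $|G|\lesssim1+\int_0^1\Im(H_t-z_t-is)^{-1}(\eta+s)^{-1}ds$. With \eqref{crude}, this shows
\begin{equation}\label{tails}
\EE\,[|G|,|G|,\rho_3,\rho_4]\la q(t)+N^{-1}.
\end{equation}

It remains to treat $y$ with $\max y_i\leq m^4/N$. Proposition \ref{P:local} and Lemma \ref{L:shell} apply at each point $z_t+iy_i$, and we compute the drift of $\Qc_t(y)$ from \eqref{flow}.

\smallskip\noindent\emph{Step 2: terms involving one factor.}
Let $G_1=(H_t-z_t-iy_1)^{-1}$. Then $\|G_1f\|_2^2=\|G_1^*f\|_2^2\leq\eta^{-1}\langle f,\rho_1f\rangle$. So \eqref{selfenergy} gives
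\[
|\langle f,G_1(\Sc[G_1]-\Sigma_1)G_1f\rangle|\la\delta^{0.49}\eta^{-1}\langle f,\rho_1f\rangle+\delta^{-1}\|f\|_2^2 .
\]
By \eqref{crude}, these terms contribute $\la\delta^{0.49}\eta^{-1}\Qc_t(y)+\eta$ to the drift.

\smallskip\noindent\emph{Step 3: terms involving two factors.}
By symmetry we consider the first two factors. Now let $G_i$ denote either $(H_t-z_t-iy_i)^{-1}$ or its complex conjugate, and define $U_i,K_i$ accordingly. Let $Z$ run over the symmetric operators $\Ds(\cdot,\cdot,\rho_3^{1/2}\phi_k,\rho_4^{1/2}\phi_l)$, indexed by $k,l$. The It\^o correction is a linear combination of the expressions
\begin{equation}\label{twoleg}
N^{-2}\sum_Z\sum_j\Tr(ZG_1v_jG_1ZG_2v_jG_2)=N^{-2}\sum_Z\iint\Cc(x,x')\Upsilon(x,x')^2,\qquad\Upsilon=G_1ZG_2 .
\end{equation}
Since $\Pi\rho_i\Pi\leq\omega$, every operator $A$ satisfies
\begin{equation}\label{slices}
\sum_Z|\Tr(ZA)|^2\leq\|\omega^{1/2}\mathsf d[\Pi A\Pi]\omega^{1/2}\|_{\HS}^2 .
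\end{equation}
If $\Pi A\Pi=f\otimes f'$ has rank one, then by \eqref{dbound} the right side is $\la\eta^{-1}\|f\|_2^2\|f'\|_\infty^2$, and also with $f,f'$ interchanged. The value $\Upsilon(x,x')$ corresponds to $f=U_1(x,\cdot)$ and $f'=U_2(x',\cdot)$. The value of $\Upsilon_0=\Pi\Upsilon\Pi$ corresponds to the same rows of $K_1$ and $K_2$. Thus \eqref{UK} gives
\[
\sum_Z|\Upsilon(x,x')|^2\la\eta^{-2},\qquad\sum_Z|(\Upsilon-\Upsilon_0)(x,x')|^2\la\nu^2\eta^{-2}.
\]
Replacing $\Upsilon$ by $\Upsilon_0$ in \eqref{twoleg} therefore costs $\la\nu/(N\eta^2)\leq\nu/\eta$. By (C2), $\iint\Cc(x,x')\Upsilon_0(x,x')^2=\int\psi^2+O(\h^\infty)$, where $\psi=\operatorname{diag}\Upsilon_0$. We bound $J^\perp\psi$ and $J\psi$ separately.

If $Jf=0$, then
\[
\Big|\int\psi f\Big|=|\Tr(G_1ZG_2\Pi f\Pi)|\leq\big\||G|^{1/2}Z|G|^{1/2}\big\|_{\HS}\,\|\omega^{1/2}f\omega^{1/2}\|_{\HS}.
\]
By \eqref{weight} and duality,
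\[
N^{-2}\sum_Z\|J^\perp\psi\|_2^2\la\delta^{1/15}\eta^{-1}[|G|,|G|,\rho_3,\rho_4].
\]

Next, $\|J\psi\|_2^2=N^{-1}|\Tr(ZG_2\Pi^2G_1)|^2$. We use \eqref{slices} and \eqref{dbound} with $\Pi A\Pi=K_2K_1$, for which $\|K_2K_1\|_{\HS}^2\lesssim N\eta^{-3}$. By \eqref{UK}, the diagonal of $K_2K_1$ differs from that of $\Pi G_2G_1\Pi$ by $O(\nu/\eta)$. By the resolvent identity, the latter is a divided difference of $z\mapsto K(z)(x,x)$. Proposition \ref{P:local} shows that it equals a constant independent of $x$, plus $O(\delta^{0.49}/\eta)$. When the two spectral parameters lie in opposite half planes this is immediate, and otherwise it follows from Cauchy's estimate. Hence
\[
N^{-2}\sum_Z\|J\psi\|_2^2\la N^{-3}\big(\delta^{1/15+0.98}N\eta^{-3}+\delta^2N\eta^{-3}\big)\lesssim\delta^{3.04}\eta^{-1}.
\]

\smallskip\noindent\emph{Step 4: conclusion.}
Taking expectations and using \eqref{tails}, we obtain
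\[
q(t)\la m^{-4}+\int_{t_3}^t\big(\delta^{1/15}q(s)+\delta^{3.04}\big)\frac{ds}\eta .
\]
Since $\delta\leq1/m$ and $\int ds/\eta\la1$, the term containing $q$ can be absorbed.
\end{proof}

\subsection{Passing to a fixed energy}
\begin{proof}[Proof of Proposition \ref{P:wick}]
Let $P$ be the spectral projection of $H_{t_2}$ onto $[1-m/N,1+m/N]$. Then $P\leq2(m/N)\Im(H_{t_2}-z_{t_2})^{-1}$, so
\[
\EE\|NP^{\otimes4}\Ds\|^2\lesssim m^4q(t_2)\la m^{0.96}.
\]
On $\Omega$ the projection $P$ has rank $O(m)$. By (C2), \eqref{supnorm} and the last part of Lemma \ref{L:shell}, the corresponding entries satisfy $e_{ijkl}=N\Ds(u_i,u_j,u_k,u_l)+O(\nu N^{2\tau})$. The squares of these errors have sum $o(1)$.

Let $\mathcal Z(E')$ be the sum of $e_{ijkl}^2$ over those quadruples whose four eigenvalues lie within $n/N$ of $E'$. The large window contains at least $m/(3n)$ disjoint windows of this form. Hence there is a deterministic $E'$, with $|E'-1|\leq m/N$, such that
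\[
\EE[\mathbf 1_\Omega\mathcal Z(E')]\la nm^{-0.04}=n^{-3}.
\]
By Markov's inequality, $\mathcal Z(E')\leq n^{-2}$ with probability $1-o(1)$.

One of the $v_j$ is the constant $\pm N^{-1/2}$. So $H_{t_2}$ contains an independent Gaussian scalar of variance $t_2/N$. Adding $1-E'$ to $H_{t_2}$ thus changes its law by $O(m/\sqrt{Nt_2})=o(1)$ in total variation. This shift does not affect the eigenfunctions, so the same conclusion holds for $\mathcal Z(1)$.
\end{proof}

\section{Comparison with the Gaussian orthogonal ensemble}\label{S:GOE}
We now condition on $H_{t_2}$. We assume that it satisfies the conclusions of Propositions \ref{P:local} and \ref{P:wick} and that $\|V_{t_2}\|_\infty\leq\nu$, which happens with probability $1-o(1)$. Put
\[
L=N(H_{t_2}-1),\qquad\lambda_i=N(E_i-1),\qquad\Vc=N(V_{t_1}-V_{t_2})=\sqrt{\Gamma N}\sum_j\xi_jv_j ,
\]
where the $\xi_j$ are standard Gaussians independent of $L$. We must find the eigenvalues of $L+\Vc$ near $0$. By \eqref{dos}, a subinterval of $[-N/2,N/2]$ of length $\ell'\geq\Gamma^{1/2}$ contains $O(\ell')$ of the $\lambda_i$. If it lies in $[-n,n]$ and $\ell'\geq C\Gamma^{1/2}$, it contains $\gtrsim\ell'$ of them.

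Let $\Jc=\{i:|\lambda_i|\leq\Gamma^4\}$. We write $P_\Ic,P_\Jc$ for the corresponding spectral projections of $L$, and put $R_\Ic=P_\Ic^\perp L^{-1}$ and $R_\Jc=P_\Jc^\perp L^{-1}$.

\subsection{Reduction to a matrix}
\begin{lemma}\label{L:schur}
There is a real number $c_L$, depending only on $L$ and with $|c_L|\la\Gamma$, such that the following holds with probability $1-o(1)$. After a shift of labels, the ordered eigenvalues of $L+\Vc$ and of the matrix $P_\Ic(L+\Vc)P_\Ic-c_L$ differ by $o(1)$ whenever one of them lies in $[-\Gamma,\Gamma]$.
\end{lemma}
\begin{proof}
Let $w=|L-i\Gamma^4|^{-1}$. By \eqref{absG}, the positivity of $\Sc$ and Lemma \ref{L:shell}, we have $\|\Sc[Nw]\|\la1$. The matrix variance of $w^{1/2}\Vc w^{1/2}$ is $\Gamma w^{1/2}\Sc[Nw]w^{1/2}$, which has norm $\la\Gamma^{-3}$. We apply \eqref{azuma} on the spectral subspace $|L|\leq N/2$. For the remaining blocks we use $\|\Vc\|\la\sqrt{\Gamma N}$, and $w\leq2/N$ on the complement of that subspace. With overwhelming probability,
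\[
\|w^{1/2}\Vc w^{1/2}\|\la\Gamma^{-3/2},\qquad\|w^{1/2}\Vc P_\Jc\|^2\la\Gamma .
\]
Let $|\lambda|\leq\Gamma^2$. A Neumann series shows that $P_\Jc^\perp(L+s\Vc-\lambda)P_\Jc^\perp$ is invertible on the range of $P_\Jc^\perp$ for $0\leq s\leq1$. The number of its negative eigenvalues is therefore independent of $s$ and $\lambda$. At $s=1$ its inverse is $R_\Jc+w^{1/2}Yw^{1/2}$, with $\|Y\|\la\Gamma^{-3/2}$. So the Schur complement of $L+\Vc-\lambda$ on the range of $P_\Jc$ differs by $\la\Gamma^{-1/2}$ from $L_1-\lambda$, where
\[
L_1=P_\Jc(L+\Vc-\Vc R_\Jc\Vc)P_\Jc .
\]
By the additivity of inertia, the eigenvalues of $L+\Vc$ in $[-\Gamma^2/2,\Gamma^2/2]$ agree with those of $L_1$ up to $o(1)$, after a shift of labels. The same argument compares $P_\Ic(L+\Vc)P_\Ic$ with $L_1+P_\Jc\Vc R_\Ic\Vc P_\Jc$. It remains to prove that
\begin{equation}\label{scalar}
P_\Jc\Vc R_\Ic\Vc P_\Jc=c_LP_\Jc+o(1)\quad\text{in probability}.
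\end{equation}

Each entry on the left is a Gaussian quadratic form, with variance at most
\[
2\Gamma^2N^2\sum_{k,l}\langle v_ku_i,R_\Ic v_lu_j\rangle^2 .
\]
The part of $R_\Ic$ with $|L|\leq N/2$ has squared Hilbert--Schmidt norm $O(1/n)$. The other part has norm $O(1/N)$, and $\sum\|v_k\|_2^2\lesssim N$. Since $\|u_i\|_\infty^4\lesssim\Gamma N^{-2}$ by \eqref{supnorm}, the variance is $O(\Gamma^3/n)$. There are $O(\Gamma^8)$ entries and $n=\Gamma^{20}$, so the fluctuation in \eqref{scalar} is $o(1)$.

The expectation is $\Gamma P_\Jc\Sc[NR_\Ic]P_\Jc$. With $G=N(L-i\sqrt n)^{-1}$, the spectral theorem gives
\[
NR_\Ic=\Re G-P_\Ic\Re G+Y,\qquad|Y|\lesssim n^{-1}|G| .
\]
As above, $\|\Sc[Y]\|\la n^{-1}$. By \eqref{selfenergy} and Proposition \ref{P:local}, $P_\Jc\Sc[G]P_\Jc=\Sigma_1P_\Jc+O(n^{-0.24})$. Finally let $f_k=\lambda_k/(\lambda_k^2+n)$. The entries of $P_\Jc\Sc[P_\Ic\Re G]P_\Jc$ are
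\[
\delta_{ij}\sum_{k\in\Ic}f_k+2f_i\delta_{ij}+\sum_{k\in\Ic}f_ke_{ikkj}.
\]
By Proposition \ref{P:wick}, the last two terms form a matrix of norm $O(n^{-1/2})$. All these errors are $o(1/\Gamma)$. Thus \eqref{scalar} holds with $c_L=\Gamma(\Re\Sigma_1-\sum_{k\in\Ic}f_k)$, and $\sum_{k\in\Ic}|f_k|\la1$.
\end{proof}

\subsection{Dyson Brownian motion and the proof of Theorem \ref{T:main}}
We recall the result that we need.

\begin{theorem}[Landon, Sosoe and Yau, Theorem 2.2 in \cite{LSY}]\label{T:LSY}
Fix $c,C>0$. Let $D$ be a deterministic real diagonal $n'\times n'$ matrix with $\|D\|\leq n'^C$, and put $m_D(\zeta)=n'^{-1}\Tr(D-\zeta)^{-1}$. Suppose that
\[
n'^{\,c-1}\leq\eta_*,\qquad r_*\leq n'^{-c},\qquad n'^{\,c}\eta_*\leq s\leq n'^{-c}r_*^2,
\]
and that $C^{-1}\leq\Im m_D(\zeta)\leq C$ for $|\Re\zeta|\leq r_*$ and $\eta_*\leq\Im\zeta\leq10$. Let $\mathcal W$ be a GOE matrix with off-diagonal variance $1/n'$. Let $\varrho_s$ be the density of the free convolution of the spectral distribution of $D$ with the semicircle law of variance $s$. Then, uniformly for $|x|\leq r_*/2$, the correlation functions of the eigenvalues of
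\[
n'\varrho_s(x)\big(D+\sqrt s\,\mathcal W-x\big)
\]
converge weakly to those of $\Sine$ as $n'\to\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $n'=\#\Ic$, which is comparable to $n$. The entries of the Gaussian matrix $P_\Ic\Vc P_\Ic$ have covariance
\[
\Gamma(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}+\delta_{ij}\delta_{kl}+e_{ijkl}).
\]
Without the last term, this is the covariance of $\sqrt\Gamma(\sqrt{n'}\,\mathcal W+\xi)$, where $\xi$ is an independent standard Gaussian scalar. That covariance is at least $2\Gamma$ as an operator on symmetric matrices. By Pinsker's inequality and Proposition \ref{P:wick}, the two laws are within $O(1/n)$ in total variation.

In view of Lemma \ref{L:schur}, it now suffices to find the local statistics of
\[
n'\big(D+\sqrt s\,\mathcal W-x\big),\qquad D=\frac1{n'}\operatorname{diag}(\lambda_i)_{i\in\Ic},\quad s=\frac\Gamma{n'},\quad x=\frac{c_L-\sqrt\Gamma\xi}{n'} .
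\]
We condition on $\xi$ and may assume $|\xi|\leq\sqrt\Gamma$. Here $m_D(\zeta)=\sum_{i\in\Ic}(\lambda_i-n'\zeta)^{-1}$. By the counting bounds above, Theorem \ref{T:LSY} applies with $\eta_*=C\Gamma^{1/2}/n'$ and $r_*=n'^{-1/10}$.

It remains to identify the density. By \cite{Biane}, $\pi\varrho_s(x)=\Im m_D(\zeta)$, where $\zeta=x+sm_D(\zeta)$ and $|\zeta-x|\leq\sqrt s$. The imaginary part of $\zeta$ is determined by the equation $\Im m_D(\zeta)/\Im\zeta=1/s$, whose left side decreases in $\Im\zeta$. Hence $n'\Im\zeta$ is comparable to $\Gamma$, and $n'|\Re\zeta|=o(n)$. We may therefore apply \eqref{dos} at $1+n'\zeta/N$. The indices outside $\Ic$ contribute $O(\Gamma/n)$, and so $\varrho_s(x)=\varrho(1)+o(1)$.

The process $\Sine$ is determined by its correlation functions, so the matrix eigenvalues, multiplied by $\varrho(1)$, converge to it in distribution. By Lemma \ref{L:schur}, so do the eigenvalues of $\varrho(1)(L+\Vc)=\varrho(1)N(H_{t_1}-1)$. Averaging over $H_{t_2}$ and $\xi$ completes the proof.
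\end{proof}

\begin{thebibliography}{Moy26b}

\bibitem[BDH25]{BDH}
A.~Black, R.~Drogin, and F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv preprint (2025).

\bibitem[B\'er77]{Berard}
P.~H. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276.

\bibitem[BGM18]{BGM}
E.~Bacry, S.~Ga\"iffas, and J.-F. Muzy, \emph{Concentration inequalities for matrix martingales in continuous time}, Probab. Theory Related Fields \textbf{170} (2018), 525--553.

\bibitem[BGS84]{BGS}
O.~Bohigas, M.-J. Giannoni, and C.~Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984), 1--4.

\bibitem[Bia97]{Biane}
P.~Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997), 705--718.

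\bibitem[Bla20]{Blair}
M.~D. Blair, \emph{The Van Vleck formula on Ehrenfest time scales and stationary phase asymptotics for frequency-dependent phases}, arXiv preprint (2020).

\bibitem[DY24]{DY}
S.~Dubova and K.~Yang, \emph{Quantum diffusion and delocalization in one-dimensional band matrices via the flow method}, arXiv preprint (2024).

\bibitem[Efe83]{Efetov}
K.~B. Efetov, \emph{Supersymmetry and theory of disordered metals}, Adv. Phys. \textbf{32} (1983), 53--127.

\bibitem[ESY08]{ESY}
L.~Erd\H os, M.~Salmhofer, and H.-T. Yau, \emph{Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. \textbf{200} (2008), 211--277.

\bibitem[EY17]{EY}
L.~Erd\H os and H.-T. Yau, \emph{A dynamical approach to random matrix theory}, Courant Lecture Notes, vol.~28, Amer. Math. Soc., 2017.

\bibitem[Fau07]{Faure}
F.~Faure, \emph{Semi-classical formula beyond the Ehrenfest time in quantum chaos. (I) Trace formula}, Ann. Inst. Fourier \textbf{57} (2007), 2525--2599.

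\bibitem[GE65]{GE}
L.~P. Gor'kov and G.~M. Eliashberg, \emph{Minute metallic particles in an electromagnetic field}, Soviet Phys. JETP \textbf{21} (1965), 940--947.

\bibitem[IV24]{IV}
M.~Ingremeau and M.~Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739 (2024).

\bibitem[LSY19]{LSY}
B.~Landon, P.~Sosoe, and H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019), 1137--1332.

\bibitem[Moy26a]{MoyTrace}
J.~Moy, \emph{A long time Gutzwiller trace formula for perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09046 (2026).

\bibitem[Moy26b]{MoyStat}
J.~Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869 (2026).

\bibitem[Sch07]{Schubert}
R.~Schubert, \emph{Semiclassical wave propagation for large times}, arXiv:0705.0134 (2007).

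\bibitem[Sog88]{Sogge}
C.~D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988), 123--138.

\bibitem[Sog14]{SoggeBook}
C.~D. Sogge, \emph{Hangzhou lectures on eigenfunctions of the Laplacian}, Annals of Mathematics Studies, vol.~188, Princeton Univ. Press, 2014.

\bibitem[SW19]{SW}
P.~von Soosten and S.~Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. \textbf{24} (2019), Paper No.~75.

\bibitem[Tro12]{Tropp}
J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[VV14]{VV}
B.~Valk\'o and B.~Vir\'ag, \emph{Random Schr\"odinger operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3709--3728.

\bibitem[YY25]{YY}
H.-T. Yau and J.~Yin, \emph{Delocalization of one-dimensional random band matrices}, arXiv preprint (2025).

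\bibitem[Zwo12]{Zworski}
M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics, vol.~138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
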